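# The Hodge index theorem in every codimension and characteristic, with an application to Hyodo–Kato cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be an ample class on a smooth projective variety of dimension $n$ over an algebraically closed field, and let $\alpha$ be a primitive algebraic cohomology class of codimension $k$. We prove that $(-1)^k\int\alpha^2h^{n-2k}\ge 0$, with equality exactly when $\alpha$ is numerically trivial. Grothendieck's standard conjecture of Hodge type therefore follows from the equality of homological and numerical equivalence, and its numerical form follows from the standard conjecture of Lefschetz type. We deduce new cases of the $p$-adic and $\ell$-adic weight–monodromy conjectures, and show that both conjectures follow from the Tate conjecture with semisimplicity over finite fields.

## 1. Introduction

Ertl and Yamada [EY] prove that the Poincaré pairing on Hyodo–Kato cohomology is perfect and compatible with Frobenius, the monodromy operator $N$, and the Hyodo–Kato map. The main open problem about these $(\varphi,N)$-modules is the *weight–monodromy conjecture*. For a smooth proper variety over a $p$-adic field, it predicts that
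$$N^r:\operatorname{gr}^W_{q+r}H^q\longrightarrow \operatorname{gr}^W_{q-r}H^q$$
is bijective for all $q,r\ge0$, where $W$ is the filtration by Frobenius weights.

The complex analogue is proved using the *positivity* of the Poincaré pairing on the strata of a semistable special fibre. In characteristic $p$, the corresponding positivity is Grothendieck's standard conjecture of Hodge type [Gr]. This paper proves the sign predicted by that conjecture for all smooth projective varieties.

A *variety* is smooth, projective and connected over an algebraically closed field, unless stated otherwise. Let $H$ be a Weil cohomology satisfying hard Lefschetz for every ample class on every variety. Examples are $\ell$-adic cohomology [De, 4.1.1] and crystalline cohomology over $\overline{\mathbb F}_p$ [KM, GM]. We omit Tate twists.

Let $X$ have dimension $n$ and let $h$ be ample. Write $A^k(X)\subset H^{2k}(X)$ for the $\mathbb Q$-span of the cycle classes. For $2k\le n$, a class $\alpha\in H^{2k}(X)$ is *primitive* if $h^{n-2k+1}\alpha=0$. We recall the standard conjectures [K1, K2].

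- $\mathrm{Hdg}(X,h)$: the form $(-1)^k\int\alpha^2h^{n-2k}$ is positive definite on primitive classes in $A^k(X)$.
- $A(X,h)$: the maps $h^{n-2k}:A^k(X)\to A^{n-k}(X)$ are bijective.
- $B(X)$: the inverses of the hard Lefschetz isomorphisms are algebraic.
- $D(X)$: homological and numerical equivalence agree on $X$.

Each of $B(X)$ and $D(X)$ implies $A(X,h)$, and $D(X\times X)$ implies $B(X)$.

### Previous results

In characteristic zero, $\mathrm{Hdg}$ follows from Hodge theory. In characteristic $p$, the only case known for all varieties was $k\le1$, the classical Hodge index theorem. Higher codimension was known for special classes.

- *Abelian varieties.* Milne [Mi] deduced the conjecture from the Hodge conjecture for CM abelian varieties, which is the main theorem of the recent preprint [OA]. Earlier unconditional cases are due to Ancona [An], Koshikawa [Ko] and Agugliaro [Ag].
- *Squares of K3 surfaces*, by Ito, Ito and Koshikawa [IIK].
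- *Certain varieties whose cohomology is algebraic*: some blow-ups of projective space [It], Hermitian varieties (see [Ha]), and projectivized toric vector bundles with suitable polarizations [LP].

Larson and Partida [LP] point out that the conjecture was open even for varieties whose cohomology is spanned by algebraic classes.

In mixed characteristic, the known cases of weight–monodromy include surfaces [RZ, Mo], $p$-adically uniformized varieties [It, dS], complete intersections in toric varieties [Sc, BKV], and hyper-Kähler varieties [IZ]. M. Saito [Sa] deduced the $\ell$-adic conjecture from $D$ together with the other standard conjectures, including $\mathrm{Hdg}$.

### New results

**Theorem A.** *Let $X$ be a variety of dimension $n$, let $h$ be ample, and let $\alpha\in A^k(X)$ be primitive. Then*
$$(-1)^k\int_X\alpha^2h^{n-2k}\ \ge\ 0,$$
*with equality if and only if $\alpha$ is numerically trivial.*

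**Corollary B.**

1. *$\mathrm{Hdg}(X,h)$ holds if and only if no nonzero primitive algebraic class is numerically trivial. In particular, $D(X)$ implies $\mathrm{Hdg}(X,h)$.*
2. *If $A(X,h)$ holds, then the ring of cycles on $X$ modulo numerical equivalence satisfies hard Lefschetz and the Hodge–Riemann relations for $h$.*

Part (1) proves $\mathrm{Hdg}$ for every variety whose cohomology is spanned by algebraic classes. Part (2) applies unconditionally to every product of curves, surfaces, abelian varieties and smooth complete intersections, since these satisfy $B$ [K1].

Now let $K/\mathbb Q_p$ be finite, and let $\mathfrak X$ be a projective strictly semistable scheme over $\mathcal O_K$. A *stratum* is a connected component of an intersection of irreducible components of its geometric special fibre.

**Theorem C.** *Suppose that $D(Z\times Z')$ holds for all strata $Z,Z'$ in a single cohomology theory, either crystalline or $\ell$-adic for one $\ell\ne p$. Then the weight–monodromy conjecture holds for the Hyodo–Kato cohomology of $\mathfrak X$, and for the $\ell$-adic cohomology of $\mathfrak X_{\overline K}$ for every $\ell\ne p$.*

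*The hypothesis holds if the cohomology of every stratum is spanned by algebraic classes. It also holds if the Chow motive of every stratum is a summand of a sum of Tate twists of motives of abelian varieties.*

Over finite fields, the Tate conjecture with semisimplicity of Frobenius implies $D$ [Ta, §2]. Assume this for one $\ell$ and all varieties over $\overline{\mathbb F}_p$. Corollary B and specialization then give $\ell$-adic $\mathrm{Hdg}$ over every field of characteristic $p$. Theorem C, alterations [dJ] and the semistable comparison theorem [Ts] give both weight–monodromy conjectures for all smooth proper varieties over $p$-adic fields. A proof of the Tate conjecture is announced in [Su]; we have not verified it and do not use it.

We do not prove $D$. By Corollary B(1), its primitive case is exactly what separates Theorem A from Grothendieck's original formulation.

### Method

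We deduce positivity from hard Lefschetz on auxiliary varieties. Section 3 shows that certain operators have real eigenvalues: a non-real eigenvalue would contradict hard Lefschetz on an iterated $\mathbb P^1$-bundle over a high power of the variety. Section 4 shows that a primitive class of the wrong sign produces a non-real eigenvalue. Section 5 settles the case of equality by a blow-up, and Section 6 proves Theorem C.

Applying hard Lefschetz to projective bundles goes back to Bloch and Gieseker [BG]. Cho [Ch] used an indefinite intersection form to construct a symplectic sphere bundle on which hard Lefschetz fails. Section 3 combines a mechanism of this kind with tensor powers.

## 2. Lefschetz operators

Let $L$ be an ample $\mathbb Q$-divisor class on a variety $Y$ of dimension $d$. Let $\Theta$ act on $H^j(Y)$ by $j-d$. There is a unique operator $\Lambda$ of degree $-2$ with $[L,\Lambda]=\Theta$, and these operators define an action of $\mathfrak{sl}_2$.

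Put $w=e^Le^{-\Lambda}e^L$. If $x$ is primitive of $\Theta$-weight $-e$, then
$$w\Big(\frac{L^ix}{i!}\Big)=(-1)^i\frac{L^{e-i}x}{(e-i)!}.\tag{2.1}$$
The operators $L,\Lambda,w$ are self-adjoint for the Poincaré pairing. On tensor products, $\Lambda$ is additive and $w$ is multiplicative.

If $[L,\phi]=0$ and $[\Theta,\phi]=m\phi$, then $\phi$ is a highest weight vector for the adjoint action. Hence
$$w^{-1}\phi w=[\Lambda,\phi]\quad(m=1),\qquad w[\Lambda,\phi]w^{-1}=-[\Lambda,\phi]\quad(m=2).\tag{2.2}$$

Define a nondegenerate form on $H^*(Y)$, with different degrees orthogonal, by
$$Q(x,y)=(-1)^{j(j-1)/2}\int x\cdot wy\qquad(x,y\in H^j(Y)).$$
It is $(-1)^j$-symmetric on $H^j$, invariant under $w$, and multiplicative under the Künneth isomorphism. By (2.1), the Lefschetz decomposition is orthogonal for $Q$. If $\alpha\in H^{2k}$ is primitive and $0\le i\le d-2k$, then
$$Q(L^i\alpha,L^i\alpha)=\frac{i!}{(d-2k-i)!}\,(-1)^k\int\alpha^2L^{d-2k}.\tag{2.3}$$

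A *rational subspace* is a finite-dimensional graded $\mathbb Q$-subspace $V=\bigoplus V^i$, with $V^i\subset H^{2i}(Y)$, whose $\mathbb Q$-bases are linearly independent over the coefficient field of $H$.

## 3. Hard Lefschetz forces real eigenvalues

**Theorem 3.1.** *Let $L$ and $M$ be $\mathbb Q$-divisor classes on a variety $Y$ of dimension $d$, with $L$ ample. Let $W$ be a rational subspace stable under $L$ and $M$, with $\dim W^i=\dim W^{d-i}$ for all $i$. Then $W$ is stable under $\Lambda$, and all eigenvalues of the $\mathbb Q$-linear map $[\Lambda,M]$ on $W$ are real.*

We first describe the matrices whose invertibility follows from hard Lefschetz.

**Definition 3.2.** Let $S$ be a square matrix over $\mathbb Q[x_1,\dots,x_s]$, and let $\Omega\subset\mathbb Q^s$. We call $S$ *realizable on $\Omega$* if there exist

- a variety $Y$, of some dimension $d$,
- an affine map $\omega:\mathbb Q^s\to\operatorname{Pic}(Y)\otimes\mathbb Q$ with $\omega(x)$ ample for $x\in\Omega$, and
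- a rational subspace $V=V^a\oplus\dots\oplus V^{d-a}$ stable under every $\omega(x)$,

such that $S(x)$ is the matrix of
$$\omega(x)^e/e!:V^a\to V^{d-a},\qquad e=d-2a,$$
in $\mathbb Q$-bases independent of $x$.

**Lemma 3.3.** *Let $S$ and $S'$ be realizable on $\Omega$.*

(a) *$S(x)$ is invertible for every $x\in\Omega$.*

(b) *Realizability is preserved by rational affine substitutions and by multiplication by constant invertible rational matrices. The $1\times1$ matrix $(y)$ is realizable on $y>0$.*

(c) *$S\otimes S'$ is realizable on $\Omega$.*

(d) *For $v\in\mathbb Q^s$, the matrix $\int_0^1S(x+tv)\,dt$ is realizable on $\{x:\ x\in\Omega,\ x+v\in\Omega\}$.*

*Proof.* Part (a) is the injectivity in hard Lefschetz. Part (b) is clear, using $Y=\mathbb P^1$ for the last assertion.

For (c), use $Y\times Y'$, $\omega+\omega'$ and $V\otimes V'$. Since $\omega^{e+1}V^a=0$, and similarly for $V'$, only one term of the binomial expansion of $(\omega+\omega')^{e+e'}/(e+e')!$ acts nontrivially in the lowest degree. That term is $S\otimes S'$.

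For (d), the class $\mu=\omega(x+v)-\omega(x)$ is independent of $x$. Choose an integer $m>0$ and a line bundle $\mathcal M$ of class $m\mu$. The bundle $Y'=\mathbb P(\mathcal O\oplus\mathcal M)$ has disjoint sections $D_0,D_1$ with $[D_0]-[D_1]=m\mu$. Put $\zeta=[D_0]/m$, so that $\zeta^2=\mu\zeta$, and put
$$\omega'(x)=\omega(x)+[D_0]/m=\omega(x+v)+[D_1]/m.$$

Suppose that $\omega(x)$ and $\omega(x+v)$ are ample. The two expressions show that a multiple of $\omega'(x)$ is base point free, because $D_0\cap D_1=\varnothing$. They also show that $\omega'(x)$ has positive degree on every irreducible curve: this is clear for fibres, and no curve lies in both sections. Hence $\omega'(x)$ is ample.

By the projective bundle formula, $V'=V\oplus\zeta V$ is a rational subspace. It is stable under $\omega'(x)$, and its extreme graded pieces are $V^a$ and $\zeta V^{d-a}$. From $\zeta^2=\mu\zeta$ we get
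$$\frac{(\omega+\zeta)^{e+1}}{(e+1)!}=\frac{\omega^{e+1}}{(e+1)!}+\zeta\int_0^1\frac{(\omega+t\mu)^e}{e!}\,dt.$$
The first term on the right kills $V^a$. This proves (d). ∎

By iterating (d), we may integrate a realizable matrix over a cube in any subset of its variables.

**Proposition 3.4.** *Let $T$ be a rational square matrix. If $y+T$ is realizable on $y>0$, then all eigenvalues of $T$ are real.*

*Proof.* Suppose that $\lambda$ is a non-real eigenvalue. Let $F=\mathbb Q(\lambda)$, with complex embeddings $\sigma_1,\dots,\sigma_g$. We construct a realizable matrix that is singular.

*Step 1.* Consider the meromorphic function
$$f(z)=\frac{\int_0^1xe^{zx}\,dx}{\int_0^1e^{zx}\,dx}=\frac{e^z}{e^z-1}-\frac1z.$$
We have $f(0)=1/2$, and $\operatorname{Re}f(2\pi\sqrt{-1}-\varepsilon)\to-\infty$ as $\varepsilon\to0^+$.

Take the point of $F\otimes\mathbb R$ that equals $2\pi\sqrt{-1}-\varepsilon$ at one complex place and $0$ at all other places, with $\varepsilon>0$ small. Since $F$ is dense in $F\otimes\mathbb R$, there is a nearby $\theta\in F$ with
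$$\int_0^1e^{\sigma_i(\theta)x}\,dx\ne0\ \text{ for all }i,\qquad\sum_{i=1}^gf(\sigma_i\theta)<0.\tag{3.1}$$

*Step 2.* The elements $1/(\lambda+j)$, for $1\le j\le g$, form a $\mathbb Q$-basis of $F$. Indeed, clearing denominators in a nontrivial relation would give a nonzero rational polynomial of degree less than $g$ vanishing at $\lambda$. Write $\theta=\sum_jc_j/(\lambda+j)$ with $c_j\in\mathbb Q$, and set
$$P(z,x)=\prod_{j=1}^g\Big(z+j+\frac{c_jx}m\Big)^m.$$
As the integer $m$ tends to infinity,
$$P(\sigma_i\lambda,x)/P(\sigma_i\lambda,0)\longrightarrow e^{\sigma_i(\theta)x}$$
uniformly on $[0,1]$. By (3.1), we can fix $m$ so large that every $j+c_jx/m$ is positive on $[0,1]$, and that
$$b=\frac{\int_0^1xP(\lambda,x)\,dx}{\int_0^1P(\lambda,x)\,dx}\in F$$
is defined and has negative trace. Then $y_0=-\operatorname{Tr}_{F/\mathbb Q}(b)$ is a positive rational number.

*Step 3.* By Lemma 3.3(b) and (c),
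$$G(x)=\bigotimes_{j=1}^g\Big(T+j+\frac{c_jx}m\Big)^{\otimes m}$$
is realizable on $[0,1]\cap\mathbb Q$. The function $y_0+x_1+\dots+x_g$ is positive on $[0,1]^g$. By Lemma 3.3, the rational matrix
$$J=\int_{[0,1]^g}(y_0+x_1+\dots+x_g)\;G(x_1)\otimes\dots\otimes G(x_g)\;dx_1\cdots dx_g$$
is therefore invertible.

Choose a complex eigenvector $e_i$ of $T$ with eigenvalue $\sigma_i\lambda$. Then $\bigotimes_ie_i^{\otimes gm}$ is an eigenvector of $J$, with eigenvalue
$$\Big(y_0+\sum_i\sigma_ib\Big)\prod_i\int_0^1P(\sigma_i\lambda,x)\,dx=0.$$
This is a contradiction. ∎

*Proof of Theorem 3.1.* By hard Lefschetz and the hypothesis on dimensions, $L^{d-2i}:W^i\to W^{d-i}$ is bijective for $2i\le d$. Thus $W$ is an $\mathfrak{sl}_2$-submodule over $\mathbb Q$.

Fix $i$ with $W^i\neq0$. Put $W^{<i}=\bigoplus_{j<i}W^j$ and $m=1+\dim W^{<i}$. The alternating tensors
$$V=\textstyle\bigwedge^mW\subset H^*(Y^m)$$
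form a rational subspace. We again write $L$ and $M$ for the sums of their pullbacks to $Y^m$. Then $V$ is stable under $M$ and is an $\mathfrak{sl}_2$-module, so its graded dimensions are symmetric. Its lowest piece is
$$V^a=\det(W^{<i})\otimes W^i.$$
On this piece, $[\Lambda,M]$ acts as $[\Lambda,M]|_{W^i}$ plus the rational scalar $\operatorname{Tr}([\Lambda,M]|_{W^{<i}})$. It therefore suffices to treat $V^a$.

Let $e=md-2a$, and let $S(t)$ be the matrix of $(L+tM)^e/e!$ on $V^a$. It is realizable on a neighbourhood of $0$. We claim that
$$S(0)^{-1}S'(0)=[\Lambda,M]\quad\text{on }V^a.\tag{3.2}$$
Both sides vanish if $e=0$. Otherwise, for $v\in V^a$, write $Mv=Lu+v_1$ with $u\in V^a$ and $\Lambda v_1=0$. Then $L^{e-1}v_1=0$, so $S'(0)v=eS(0)u$. Also $[\Lambda,M]v=\Lambda Lu=eu$. This proves (3.2).

For small rational $\varepsilon>0$, put
$$F_0=\int_0^1S(\varepsilon x)\,dx,\qquad F_1=\int_0^1xS(\varepsilon x)\,dx.$$
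By Lemma 3.3, $F_0$ is invertible, and $yF_0+F_1=\int_0^1(y+x)S(\varepsilon x)\,dx$ is realizable on $y>0$. Proposition 3.4 shows that $F_0^{-1}F_1$ has real eigenvalues. But
$$F_0^{-1}F_1=\frac12+\frac{\varepsilon}{12}S(0)^{-1}S'(0)+O(\varepsilon^2).$$
So the matrix in (3.2) is a limit of matrices with real eigenvalues, and its eigenvalues are real. ∎

## 4. The inequality

### Reduction to the middle degree

Let $\alpha\in A^k(X)$ be primitive, and put $e=n-2k$. Let $\eta$ be the hyperplane class of $\mathbb P^e$. On $X\times\mathbb P^e$, which has dimension $2(k+e)$, consider
$$\alpha'=\sum_{j=0}^e(-1)^j\alpha h^j\eta^{e-j}.\tag{4.1}$$
Then $(h+\eta)\alpha'=0$, and
$$(-1)^{k+e}\int\alpha'^2=(e+1)(-1)^k\int\alpha^2h^e.$$
The case $k=0$ of Theorem A is trivial. The inequality in Theorem A thus reduces to the following statement.

**Proposition 4.1.** *Let $\dim X=2k\geq2$, and let $\alpha\in A^k(X)$ satisfy $h\alpha=0$. Then $(-1)^k\int\alpha^2\ge0$.*

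*Proof.* Write $\alpha^2=ch^{2k}$ with $c\in\mathbb Q$. We may assume $c\ne0$, and we must show that $(-1)^kc>0$. The ring
$$R=\mathbb Q[h]/(h^{2k+1})\oplus\mathbb Q\alpha$$
is a rational subspace of $H^*(X)$, since $\alpha\ne0$, $h\alpha=0$ and $h^{k+1}\ne0$. It is an $\mathfrak{sl}_2$-submodule, and $\mathbb Q\alpha$ is a trivial summand.

*Step 1: a vector bundle.* For every vector bundle $\mathcal F$ on $X$, there is a vector bundle $\mathcal F'$ with $[\mathcal F]+[\mathcal F']\in\mathbb Z[\mathcal O_X]$ in $K_0(X)$. For globally generated $\mathcal F$, take the kernel of a surjection from a trivial bundle. Duals of globally generated bundles follow by duality. Every bundle is a quotient of such a dual, which gives the general case.

The Chern character $K_0(X)_{\mathbb Q}\to CH^*(X)_{\mathbb Q}$ is bijective [Fu, Example 15.2.16]. Hence there is a vector bundle $\mathcal E$, of rank $r>2k$, such that $\operatorname{ch}(\mathcal E)-r$ is a nonzero multiple of $\alpha$ in cohomology. After rescaling $\alpha$, which does not change the sign of $c$, Newton's identities give
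$$c(\mathcal E)=\exp(-\alpha)=1-\alpha+\alpha^2/2.$$

On the bundle $\mathbb P(\mathcal E)$ of lines, put $\xi=c_1(\mathcal O(1))$. For large integers $t$, the class $h+\xi/t$ is ample. Put $x=\xi/t$ and $s=t^{-k}$. By the projective bundle formula, $R$ and $x$ generate a rational subspace isomorphic to the ring
$$W_s=R[x]\big/\big(x^r-s\alpha x^{r-k}+\tfrac12s^2\alpha^2x^{r-2k}\big).$$

*Step 2: a first-order perturbation.* Regard $s$ as a parameter, and identify every $W_s$ with the graded vector space $W=\bigoplus_{j<r}Rx^j$. Multiplication by $h$ does not depend on $s$. Let $L_s$ be multiplication by $h+x$. A dot will denote the derivative at $s=0$. For $a\in R$,
$$\dot L(ax^{r-1})=a\alpha x^{r-k},\qquad \dot L(ax^j)=0\quad(j<r-1).\tag{4.2}$$

The ring $W_0=R\otimes\mathbb Q[x]/(x^r)$ is a tensor product of $\mathfrak{sl}_2$-modules. Thus $L_s$ satisfies hard Lefschetz for all $s$ near $0$. The corresponding operator $\Lambda_s$ is the unique solution of a linear system, so it is a rational function of $s$, regular at $0$. Put
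$$T_s=[\Lambda_s,h]\,\big|_{W^k}.$$
By Theorem 3.1, $T_s$ has real eigenvalues when $s=t^{-k}$ and $t$ is large.

The operator $T_0$ acts on $R^jx^{k-j}$ by $2k-2j$. It is diagonalizable, with kernel $R^k=\mathbb Qh^k\oplus\mathbb Q\alpha$. Let $U$ be the endomorphism of $R^k$ given by $\dot T$ followed by projection along the other eigenspaces. Expanding the determinant in blocks gives
$$\lim_{s\to0}s^{-2}\det(sz-T_s)=\kappa\det(z-U),\qquad\kappa\ne0,$$
locally uniformly in $z\in\mathbb C$. By Hurwitz's theorem, $U$ has real eigenvalues.

The involution $\alpha\mapsto-\alpha$ of $R$ conjugates $L_s$ to $L_{-s}$, and hence $U$ to $-U$. Therefore
$$U\alpha=b\,h^k,\qquad Uh^k=b'\alpha$$
for some $b,b'\in\mathbb Q$. Since the eigenvalues of $U$ are real,
$$bb'\ge0.\tag{4.3}$$

*Step 3: self-adjointness.* Let $\langle u,v\rangle_s$ be the integral over $X$ of the coefficient of $x^{r-1}$ in $uv\in W_s$. This pairing is nondegenerate at $s=0$, because $c\neq0$, and hence for $s$ near $0$. The operators $h$ and $\Lambda_s$ are self-adjoint, so $[\Lambda_s,h]$ is skew-adjoint. By (2.2), it anticommutes with $w_s$. Thus $T_s$ is self-adjoint for the form
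$$(u,v)_s=\langle u,w_sv\rangle_s\quad\text{on }W^k.$$

In particular, the eigenspaces of $T_0$ are orthogonal for $(\ ,\ )_0$. Differentiating $(T_su,v)_s=(u,T_sv)_s$ for $u,v\in\ker T_0$ shows that $U$ is self-adjoint for $(\ ,\ )_0$.

By (2.1), $w_0h^k=(-1)^kh^kx^{r-1}/(r-1)!$ and $w_0\alpha=\alpha x^{r-1}/(r-1)!$. In the basis $h^k,\alpha$, the form $(\ ,\ )_0$ is therefore a positive multiple of $\operatorname{diag}((-1)^k,c)$. Hence $(-1)^kb=cb'$, and
$$bb'=(-1)^kb^2/c.\tag{4.4}$$
By (4.3) and (4.4), it remains only to prove that $b\ne0$.

*Step 4: $b\neq0$.* Put $v=\dot\Lambda\alpha\in W^{k-1}$. This is a homogeneous polynomial of degree $k-1$ in $h$ and $x$. Since $h\alpha=0$, we have $\dot T\alpha=-hv$. Thus $-b$ is the coefficient of $h^{k-1}$ in $v$.

Differentiating $[L_s,\Lambda_s]=\Theta$ gives $[L_0,\dot\Lambda]+[\dot L,\Lambda_0]=0$. Apply this to $\alpha x^j$. The vector $\Lambda_0(\alpha x^j)$ is a multiple of $\alpha x^{j-1}$ (zero if $j=0$), so $\dot L$ kills it. By (4.2),
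$$\dot\Lambda(\alpha x^{j+1})=L_0\dot\Lambda(\alpha x^j)\quad(j<r-1),\qquad L_0\dot\Lambda(\alpha x^{r-1})=\Lambda_0(\alpha^2x^{r-k}).$$
Consequently, in $\mathbb Q[h,x]/(h^{2k+1},x^r)$,
$$(h+x)^rv=c\,\Lambda_0(h^{2k}x^{r-k})=c\big(2k\,h^{2k-1}x^{r-k}+k(r-k)\,h^{2k}x^{r-k-1}\big).\tag{4.5}$$
In particular, $v\ne0$.

Suppose that $b=0$. Then $k\ge2$ and $v=xv'$, with $v'\ne0$ of degree $k-2$. By (4.5), the polynomial $x(h+x)^rv'$ lies in the ideal $(h^{2k-1},x^r)$. Hence
$$(h+x)^rv'=0\quad\text{in }\mathbb Q[h,x]/(h^{2k-1},x^{r-1}).$$
This is the cohomology ring of $\mathbb P^{2k-2}\times\mathbb P^{r-2}$, a variety of dimension $r+2(k-2)$, and $v'$ is nonzero in it. This contradicts hard Lefschetz. So $b\ne0$. ∎

## 5. The case of equality

**Proposition 5.1.** *In the situation of Proposition 4.1, let $\Gamma\subset X$ be a smooth connected closed subvariety of dimension $k$ with $a=\int_\Gamma\alpha\ne0$. Then $(-1)^k\int\alpha^2>0$.*

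*Proof.* Let $Y$ be the blow-up of $X$ along $\Gamma$, with exceptional divisor $j:D\hookrightarrow Y$. We omit pullbacks from the notation. Let $c_i$ be the Chern classes of the normal bundle of $\Gamma$, and put
$$f(z)=z^k+c_1z^{k-1}+\dots+c_k.$$
The class $\zeta=-[D]|_D$ satisfies $f(\zeta)=0$, and $\zeta^{k-1}$ has degree one on the fibres of $D\to\Gamma$. For large integers $t$, the class $L_t=th-[D]$ is ample, and its restriction to $D$ is $th+\zeta$.

Let $q_t\in A^{k-1}(D)$ be the value at $z=\zeta$ of the polynomial $(f(z)-f(-th))/(z+th)$. With $\delta=\int_\Gamma h^k>0$, put
$$\nu=\int_\Gamma f(-th)=(-1)^k\delta t^k+O(t^{k-1}).$$
Since $H^{2k}(\Gamma)$ is one-dimensional, $\alpha|_\Gamma=(a/\nu)f(-th)$. Using $h\alpha=0$, we obtain
$$L_t\,\alpha=-\frac a\nu\,j_*f(-th),\qquad L_t\,j_*q_t=-j_*f(-th).$$
Hence
$$\alpha_t=\alpha-\frac a\nu\,j_*q_t$$
is an algebraic class on $Y$ killed by $L_t$.

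We compute its square. First, $\int\alpha\,j_*q_t=a$. Next, $\int(j_*q_t)^2=-\int_D\zeta q_t^2$. This is a polynomial in $t$ of degree at most $k$. Since $\dim\Gamma=k$, no $c_i$ contributes to the coefficient of $t^k$. To find that coefficient we may therefore replace $q_t$ by $\sum_{i=0}^{k-1}(-th)^i\zeta^{k-1-i}$, which gives
$$\int_D\zeta q_t^2=(k-1)(-1)^k\delta t^k+O(t^{k-1}).$$
Proposition 4.1, applied to $(Y,L_t,\alpha_t)$, now yields
$$0\le(-1)^k\int_Y\alpha_t^2=(-1)^k\int_X\alpha^2-\frac{(k+1)a^2}{\delta t^k}+O(t^{-k-1}).$$
Taking one sufficiently large $t$ proves the proposition. ∎

*Proof of Theorem A.* The inequality was proved in Section 4, and numerically trivial classes clearly give equality. Suppose that $k\ge1$ and that $\alpha$ is not numerically trivial. Then $\alpha$ has nonzero degree on some integral subscheme of dimension $k$. By de Jong's theorem [dJ, Theorem 4.1], that subscheme admits a generically finite surjection from a smooth projective variety $\Gamma$. Thus $\int_\Gamma\alpha\ne0$.

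An embedding $\Gamma\subset\mathbb P^m$ gives an embedding $\Gamma\subset X\times\mathbb P^m$. The pullback of $\alpha$ to $X\times\mathbb P^m$ is primitive for the product polarization, and the number in Theorem A is multiplied by a positive binomial coefficient. We may therefore assume $\Gamma\subset X$.

The class $\alpha'$ of (4.1) has degree $\int_\Gamma\alpha\ne0$ on $\Gamma\times\mathbb P^e$. Proposition 5.1 gives the strict inequality. ∎

*Proof of Corollary B.* Part (1) is immediate. For (2), the hypothesis says that $A^*(X)$ is an $\mathfrak{sl}_2$-submodule over $\mathbb Q$. The numerically trivial classes form the radical of the Poincaré pairing on $A^*(X)$. This radical is a submodule, because $L$ and $\Lambda$ are self-adjoint. The quotient therefore satisfies hard Lefschetz, and its primitive classes lift to primitive classes in $A^*(X)$. Now apply Theorem A. ∎

The next consequence extends the positivity of the Rosati involution.

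**Corollary 5.2.** *Let $Z,Z'$ be polarized varieties satisfying $B$. Let $f:H^j(Z)\to H^{j'}(Z')$ be algebraic, and let $f^\dagger$ be its adjoint for the forms $Q$. Then $f^\dagger$ is algebraic, and $\operatorname{Tr}(f^\dagger f)$ is a nonnegative rational number. It is zero only if $f$ is numerically trivial.*

*Proof.* Conjecture $B$ implies that $\Lambda$ and the Künneth projectors are algebraic, and it is stable under products [K1, §2]. Hence $f^\dagger=\pm w^{-1}f^tw$ is algebraic, where $f^t$ is the transposed correspondence.

Write the class of $f$ as $u=\sum_iwa_i\otimes b_i$, with $a_i\in H^j(Z)$ and $b_i\in H^{j'}(Z')$. Then $f(x)=\pm\sum_iQ(x,a_i)b_i$, so
$$\operatorname{Tr}(f^\dagger f)=\sum_{i,i'}Q(a_i,a_{i'})Q(b_i,b_{i'})=Q(u,u).$$
The Lefschetz components of $u$ are algebraic. The claim follows from (2.3) and Theorem A. ∎

## 6. Weight–monodromy

We now prove Theorem C. The use of a Laplacian follows the complex argument of M. Saito and of Guillén and Navarro Aznar; see [GN, Sa]. The Hyodo–Kato isomorphism lets us pass between $\ell$-adic and $p$-adic coefficients.

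### The weight spectral sequence

Let $H$ be $\ell$-adic or crystalline cohomology over $\overline{\mathbb F}_p$. Let $Y^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of the geometric special fibre. Polarize all these varieties by one ample line bundle on $\mathfrak X$, and put $C_m=H^*(Y^{(m)})$.

Let $\rho:C_m\to C_{m+1}$ be the alternating sum of the restriction maps. Let $\gamma:C_{m+1}\to C_m$ be its Poincaré transpose, an alternating sum of Gysin maps.

We use the weight spectral sequence of Rapoport–Zink [RZ] and its Hyodo–Kato analogue, due to Mokrane [Mo] and Nakkajima [Na]; see also [Sa, §2]. After normalizing the signs of its summands, it has the following description. Let $S^m$ be the space of rational forms of degree $m$ in two variables $u,v$. The first page, its differential and its monodromy operator are
$$E=\bigoplus_mC_m\otimes S^m,\qquad d=\rho\,v+\gamma\,\partial_u,\qquad N=v\,\partial_u.$$
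The summand $H^j(Y^{(a+b)})\otimes u^av^b/a!$ is the usual term $H^j(Y^{(a+b)})(-a)$. It has cohomological degree $q=j+a+b$ and weight $q+a-b$.

The sequence degenerates at the second page. Thus $\ker d/\operatorname{im}d$, with the operator induced by $N$, is the weight-graded $\ell$-adic or Hyodo–Kato cohomology.

Its total dimension $\beta$ is the sum of the Betti numbers of the generic fibre, and so is independent of $H$. In the crystalline case, this follows from the Hyodo–Kato isomorphism with de Rham cohomology [HK, Theorem 5.1].

### Step 1: the Laplacian

The relation $d^2=0$ gives $\rho^2=\gamma^2=0$, and $\rho\gamma+\gamma\rho=0$ on $C_m$ for $m\ge1$. Both $\rho$ and $\gamma$ commute with $L$ and have $\Theta$-weight one. The map $\rho$ preserves cohomological degree, while $\gamma$ raises it by two. By the definition of $Q$ and (2.2),
$$\rho^\dagger=w^{-1}\gamma w=[\Lambda,\gamma],\qquad\gamma^\dagger=-w^{-1}\rho w=-[\Lambda,\rho].$$
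Applying $[\Lambda,\cdot\,]$ to the three relations gives
$$\rho\gamma^\dagger+\gamma^\dagger\rho=0,\qquad\gamma\rho^\dagger+\rho^\dagger\gamma=0,$$
$$\rho\rho^\dagger+\rho^\dagger\rho=\gamma\gamma^\dagger+\gamma^\dagger\gamma\quad\text{on }C_m\ \ (m\ge1).$$

Give $S^m$ the inner product for which monomials are orthogonal and $u^av^b$ has squared length $a!\,b!$. Its tensor product with $Q$ is a form on $E$, for which $d^\dagger=\rho^\dagger\partial_v+\gamma^\dagger u$.

Put $\Delta=dd^\dagger+d^\dagger d$. Expanding, and using the identities above together with $u\partial_u+v\partial_v=m$ on $S^m$, we find
$$\Delta=\bigoplus_m\Delta_m\otimes1,\qquad\Delta_m=m(\rho\rho^\dagger+\rho^\dagger\rho)+\rho^\dagger\rho+\gamma\gamma^\dagger.$$
Each $\Delta_m$ preserves cohomological degree. If $C_m^0$ denotes its generalized kernel, then the generalized kernel of $\Delta$ is
$$E^0=\bigoplus_mC_m^0\otimes S^m.$$

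The operator $\Delta$ commutes with $d$ and is homotopic to zero. So the inclusion $E^0\subset E$ is a quasi-isomorphism, and
$$\dim E^0\ge\beta,\quad\text{with equality if and only if }d|_{E^0}=0.\tag{6.1}$$

If $d|_{E^0}=0$, then weight–monodromy holds for $H$. Indeed, the second page is then $E^0$, and $N^{a-b}$ sends $u^av^b$ to a nonzero multiple of $u^bv^a$ whenever $a\ge b$.

### Step 2: $\dim E^0$ is independent of $H$

We use the theorem of Katz and Messing [KM, Theorem 2]. Over $\overline{\mathbb F}_p$, the Künneth projectors are represented by cycles independent of $H$. Moreover, the characteristic polynomial on $H^j$ of a correspondence of degree zero is rational and independent of $H$.

Let $H_0$ be the theory in which the hypothesis of Theorem C holds, and let $Z$ be a stratum of dimension $n$. Since $D(Z\times Z)$ implies $B(Z)$, there are cycles $\theta_j$ inducing the inverses of $L^{n-j}:H_0^j(Z)\to H_0^{2n-j}(Z)$.

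By Katz–Messing, $\theta_jL^{n-j}$ is unipotent on $H^j(Z)$ for every $H$. Hence $\theta_j$ induces an algebraic isomorphism $H^{2n-j}(Z)\to H^j(Z)$. The existence of such isomorphisms is equivalent to $B(Z)$ [K1, Theorem 2.9]. So $\Lambda$ is algebraic for every $H$.

The numerical class of a cycle representing $\Lambda$ is independent of $H$. Indeed, in the finite-dimensional algebra of numerical self-correspondences of $Z$, each such class completes the same pair $(L,\Theta)$ to an $\mathfrak{sl}_2$-triple, and this completion is unique.

It follows that $\Delta_m$ is represented in all the theories by numerically equivalent cycles. By the Lefschetz trace formula and the Künneth projectors, the traces of its powers are rational and independent of $H$. So the characteristic polynomial of $\Delta$ is rational and independent of $H$. In particular, $\dim E^0$ is independent of $H$.

### Step 3: positivity

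Work in the theory $H_0$. Call an endomorphism of $E$ *algebraic* if its matrix entries, with respect to the strata and the monomials, are algebraic correspondences. By Corollary 5.2 and the hypothesis $D$, every nonzero algebraic endomorphism $f$ of $E$ satisfies $\operatorname{Tr}(f^\dagger f)>0$.

By Step 2, the spectral projector $\pi$ onto $E^0$ is a polynomial in $\Delta$ with rational coefficients. It is therefore algebraic and self-adjoint. Since $\Delta$ is nilpotent on $E^0$,
$$\operatorname{Tr}\big((d\pi)^\dagger d\pi\big)+\operatorname{Tr}\big((d^\dagger\pi)^\dagger d^\dagger\pi\big)=\operatorname{Tr}(\pi\Delta\pi)=0.$$
Hence $d\pi=0$.

By (6.1), $\dim E^0=\beta$ for $H_0$. Both sides are independent of the theory, so $\dim E^0=\beta$ for every $H$. By Step 1, weight–monodromy holds for every $H$.

### Step 4: the unconditional cases

If the cohomology of every stratum is spanned by algebraic classes, the same is true of products of strata. Poincaré duality then gives $D$ for these products.

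In the second case of Theorem C, let $\mathcal A$ be the product of all the abelian varieties involved. Clozel [Cl] proved that an abelian variety over $\overline{\mathbb F}_p$ satisfies $D$ in $\ell$-adic cohomology for a set of primes $\ell$ of positive density. Choose such a prime for $\mathcal A\times\mathcal A$. The property $D$ passes to sums, Tate twists and summands of motives, so it holds for every $Z\times Z'$. This completes the proof of Theorem C. ∎
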